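# Dynamic $(1+\epsilon)\ln n$-Approximate Set Cover in $O(f+\operatorname{polylog} n)$ Update Time with Constant Recourse

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $\epsilon>0$, we maintain a $(1+\epsilon)\ln n$-approximate weighted set cover under element insertions and deletions in $O(f+\operatorname{polylog} n)$ amortized time, with $O(1)$ amortized recourse. The algorithm is randomized and works against an adaptive adversary. The best previous update time for any logarithmic approximation was $O(f\log n)$, and $\Omega(f)$ time is needed to read an insertion. We also give a deterministic algorithm with the same ratio and recourse and $O(f\log n)$ update time. No bound depends on the costs.

## 1. Introduction

We are given a family of sets $S$ with costs $c(S)>0$. Starting from an empty universe, each update deletes an element or inserts one, together with the list of the at most $f$ sets that contain it. At most $n$ elements are live at any time. We must maintain a cover of the live elements whose cost is close to the current optimum, $\mathrm{OPT}$. The *recourse* is the number of sets added to or removed from the cover. Let $C$ be the ratio of the largest cost to the smallest.

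Ratio $(1-\epsilon)\ln n$ is NP-hard even statically [DS14]. The table lists the best known dynamic bounds for weighted instances. Starred bounds are worst-case and the others are amortized.

| Reference | Ratio | Update time | Recourse |
|---|---|---|---|
| [GKKP17] | $O(\log n)$ | $O(f\log n)$ | $O(\log n)$ |
| [GKKP17] | $O(\log n)$ | polynomial | $O(1)$ |
| [SU23] | $(1+\epsilon)\ln n$ | $O(\epsilon^{-5}f\log n)$ | $O(\epsilon^{-4}\min\{\log n,\log C\})$ |
| [SUZ24] | $(1+\epsilon)\ln n$ | $O(\epsilon^{-2}f\log n)^*$ | – |
| [SU26] | $(2+\epsilon)\ln n$ | $O(\epsilon^{-2}f\log n+C/\epsilon)^*$ | $O(C/\epsilon)^*$ |
| [BCFP26], $C\le n^{O(1)}$ | $O(\log n)$ | $O(f\operatorname{polylog}(fn))^*$ | $O(\log^2n)^*$ |
| [PS26] | $O(\log n)$ | $O(f\log n)^*$ | $O(1)^*$ |

Solomon, Uzrad and Zhang [SUZ24] ask whether $O(f\log n)$ can be improved, even with amortization. Paul and Solomon [PS26] note that it is still the best bound for logarithmic approximation, even with unrestricted recourse. Our main theorem improves it.

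**Theorem 1.** Let $\epsilon\in(0,1)$, $n\ge n_0(\epsilon)$ and $f\le n^{\ln n}$. There is a randomized algorithm for dynamic weighted set cover with the following guarantees, against an adversary that sees its entire state.

1. Its expected amortized update time is $O(\epsilon^{-3}f)+(\log n)^{O(1/\epsilon)}$.
2. For every outcome of its coins, it maintains a cover and has amortized recourse $O(\epsilon^{-2})$.
3. After each update, the cover is $(1+\epsilon)\ln n$-approximate with probability at least $1-n^{-\ln n}$.

For fixed $\epsilon$ and $f$ above a polylogarithmic threshold, the update time is thus an optimal $O(f)$.

**Theorem 2.** Suppose every set has at most $\sigma$ live elements (for example, $\sigma=n$), where $\ln\sigma\ge c_0/\epsilon$ for an absolute constant $c_0$. A deterministic algorithm maintains a $(1+\epsilon)\ln\sigma$-approximate weighted set cover with amortized update time $O(\epsilon^{-5}f\log\sigma)$ and amortized recourse $O(\epsilon^{-2})$.

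Theorem 2 keeps the ratio and time of the main theorem of [SU23], which also assumes $\ln n=\Omega(1/\epsilon)$, and removes the logarithmic factor from its recourse. To our knowledge, constant recourse at ratio $(1+\epsilon)\ln n$ was not known for general costs, even with polynomial update time.

**Dominating set.** As in [SUZ24], an edge update is simulated by deleting and reinserting its two endpoints as elements. The initial $n$ insertions count as updates. For maximum degree $\Delta$ and fixed $\epsilon$, Theorem 1 gives ratio $(1+\epsilon)\ln n$ in time $O(\Delta+\operatorname{polylog}n)$. When $\ln\Delta\ge c_0/\epsilon$, Theorem 2 gives ratio $(1+\epsilon)\ln(\Delta+1)$ in time $O(\Delta\log\Delta)$. Both have constant recourse. The previous update time was $O(\Delta\log n)$.

**Limitations.** Our bounds are amortized, so they do not subsume the starred ones. For $f$ below a polylogarithmic threshold, Theorem 1 does not improve on $O(f\log n)$.

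**Model.** The bounds $n,f,\sigma$ are known. Arithmetic on reals, including $\exp$, $\ln$ and floor, and biased coin flips take unit time. Each set has arrays of size $\operatorname{poly}(\epsilon^{-1}\log n)$, zeroed in preprocessing.

### Approach and credits

As in [GKKP17, SU23], an element changes level $O(\log n)$ times on average. Those algorithms report each change to all $f$ sets containing the element. We avoid most of these reports, in three steps.

* A local search attains ratio $(1+\epsilon)\ln n$ and keeps levels nearly monotone (Section 2).
* Improving moves are detected mostly from samples (Section 5).
* The elements involved in a move are listed by an index in which each element is filed only a constant number of times on average (Section 6). This requires elements to arrive in suitable batches, which a buffer supplies (Section 4).

Levels, multiple copies of a set, and level-dependent element weights come from [GKKP17]. Our lower bound on weights plays the role of the volume flooring of [PS26]. Potential-guided local search for covering appears in [GL20, GLL23]. The buffer is a lazy relative of dynamic primal–dual schemes such as that of [GKKP17]. The index builds on the logarithmic method [BS80], and the sampler uses the dyadic decomposition familiar from [DNPR10].

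## 2. The local search

Fix $\epsilon\le1/100$ with $1/\epsilon$ an integer. We prove ratio $(1+O(\epsilon))\ln n$; rescaling $\epsilon$ gives the theorems. Put
$$L=\lceil\ln n\rceil\ge1/\epsilon,\qquad A=20/\epsilon,\qquad \Lambda=4\epsilon^{-1}\ln L,\qquad \Gamma=L^{3/\epsilon}.$$

A *level* is an integer multiple of $\epsilon$. Losing a factor $e^\epsilon$, round the costs so that $c(S)=e^{-b(S)}$ for a level $b(S)$. For an element $u$, let $b(u)=\max_{S\ni u}b(S)$.

The *core* is a subset of the live elements, partitioned into *groups*. A group $(S,x,G)$ consists of a set $S$, a level $x$, and members $G\subseteq S$. Several groups may use the same set, and empty groups are discarded. The core's cover consists of the sets that have a group. Sums over "$u\in S$" range over core elements.

A core element $u$ has the level $\ell(u)$ of its group. Its *anchor* $a(u)$ is its highest level since it last entered the core. For real $x$, writing $r=x-b(u)$, define
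$$\phi_u(x)=Ae^{-\epsilon r}+e^{-r/\Lambda}+e^{-r/L}+\tfrac1L e^{-\epsilon(x-a(u))}.$$
The first term will pay for recourse, the second for exact bookkeeping at low levels, and the third for all level changes. The fourth keeps $u$ near its anchor.

Define the *weight*, *gain* and *price* of $u$ by
$$w_u(x)=-\phi_u'(x),\qquad g_u(y)=\max\{0,\phi_u(\ell(u))-\phi_u(y)\},\qquad p_u=w_u(\ell(u))\,e^{-\ell(u)}.$$
All four terms of $\phi_u$ decay at rate at most $\epsilon$, so
$$0<w_u\le\epsilon\phi_u,\qquad e^{-\epsilon t}w_u(x)\le w_u(x+t)\le w_u(x)\quad(t\ge0).\tag{1}$$
The third term gives
$$w_u(x)\ge e^{-2}/L\quad\text{for }x\le b(u)+2L.\tag{2}$$

Apart from deletions, the core changes only by the following operations.

* **Entry.** Live elements outside the core form a new group $(S,x,G)$. This is allowed if $c(S)e^x\le e^2|G|$ and $x\ge b(u)+1$ for all $u\in G$.
* **Raise.** Core elements $G\subseteq S$ of levels below $y$ move to a new group $(S,y,G)$, and then their anchors are updated. This is allowed if $\sum_{u\in G}g_u(y)\ge(1+\epsilon)c(S)e^y$.
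* **Drop.** A group $(S,x,G)$ is *weak* if $\sum_{u\in G}w_u(x)<e^{-3\epsilon}c(S)e^x$. A weak group may be lowered to level $x-\epsilon$. Each member with $\phi_u(x-\epsilon)\ge A$ is then *ejected* from the core.

The *movement* of a raise or drop is $\sum_{u\in G}|\phi_u(\text{new level})-\phi_u(\text{old level})|$, computed with the old anchors.

**Lemma 3.** Between operations, every core element satisfies
$$\phi_u(\ell(u))<A,\qquad w_u(\ell(u))\le20,\qquad b(u)<\ell(u)\le a(u)\le b(u)+2L,\qquad e^{a(u)-\ell(u)}\le\Gamma.$$

*Proof.* Anchors are at least $b(u)+1$. So whenever $\ell(u)=a(u)$,
$$\phi_u(\ell(u))\le Ae^{-\epsilon}+3\le A-16.\tag{3}$$
This covers entries and raises that change the anchor. Other raises decrease $\phi_u(\ell(u))$, and drops eject all violators. Hence $\phi_u(\ell(u))<A$.

By (1), $w_u(\ell(u))\le20$. The first term of $\phi_u$ gives $\ell(u)>b(u)$. The fourth gives $e^{a(u)-\ell(u)}\le(AL)^{1/\epsilon}\le\Gamma$. Finally, a new group $(S,x,G)$ has $c(S)e^x\le An\le e^{2L}$, so $x\le b(S)+2L\le b(u)+2L$ for its members. ∎

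**Lemma 4.** Consider $T$ updates, interleaved with any allowed operations.

* (a) The total movement is $O(T/\epsilon^2)$.
* (b) Elements enter or are ejected $O(T/\epsilon)$ times.
* (c) The sum of $c(S)e^y$ over all raises is $O(T/\epsilon^2)$, and so is the recourse of the core's cover.
* (d) Elements change level $O(TL/\epsilon^3)$ times.

*Proof.* Let $n_{\rm out}$ count the live elements outside the core. Use the nonnegative potential
$$\Phi=\sum_{(S,x,G)}c(S)e^x+\sum_{u\in\text{core}}\Big[\phi_u(\ell(u))+\frac\epsilon L\big(b(u)+2L-a(u)\big)\Big]+(A-1)\,n_{\rm out}.$$
An insertion adds $A-1$, and a deletion does not increase $\Phi$. By (3), neither does an entry, since $A-16+2\epsilon+e^2<A-1$.

A raise with movement $\mu$ decreases $\Phi$ by at least $\mu-\mu/(1+\epsilon)\ge\epsilon\mu/2$ before anchors are updated. Increasing an anchor by $t$, up to the current level, adds $(1-e^{-\epsilon t})/L\le\epsilon t/L$ to $\phi_u(\ell(u))$. The other term in the bracket pays for this.

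For a drop, let $s=c(S)e^x$. The first sum decreases by at least $(1-e^{-\epsilon})s\ge\epsilon e^{-\epsilon}s$. By (1), the movement is $\mu\le\epsilon e^{\epsilon^2}e^{-3\epsilon}s\le\epsilon e^{-2\epsilon}s$. So $\Phi$ decreases by at least $(e^\epsilon-1)\mu\ge\epsilon\mu$. Each ejection then decreases $\Phi$ by at least $1$.

The total increase of $\Phi$ is at most $AT$, which proves (a) and (b). Each raise has $1\le c(S)e^y\le\mu$, since $y>b(S)$. Groups are created only by entries and raises, so (c) follows. By (2), each level change contributes movement $\Omega(\epsilon/L)$, which gives (d). ∎

A *band* is an interval $B=[z,z+1/\epsilon)$ with $z\in\epsilon^{-1}\mathbb Z$. A *test* is a triple $(S,B,y)$, where $B$ meets $[b(S),b(S)+L)$ and $y$ is a level in $(z,z+1/\epsilon+1]$. Let
$$G(S,B,y)=\{u\in S:\ \ell(u)\in B,\ \ell(u)<y\}.$$
The *gain* of the test is $\sum_{u\in G(S,B,y)}g_u(y)$, and its *threshold* is $c(S)e^y$. An element contributes to $O(f/\epsilon^2)$ tests.

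A band $B$ meeting $[b(S),b(S)+L)$ is *calm for $S$* if every test $(S,B,y)$ has gain at most $1+3\epsilon$ times its threshold.

**Lemma 5.** The elements of $S$ whose level lies in a band calm for $S$, or is at least $b(S)+L$, have total price at most $e^{34\epsilon}L\,c(S)$.

*Proof.* Elements of level at least $b(S)+L$ each have price at most $20c(S)/n$, so together they contribute at most $20c(S)$.

Let $B$ be calm. Put $[z_1,z_2)=B\cap[b(S),b(S)+L)$ and $Z=z_2+1$. Let $U$ be the elements of $S$ with level in $[z_1,z_2)$. Rounding a real $y\in(z_1,Z]$ up to a level gives
$$\sum_{u\in U}g_u(y)\,e^{-y}\le e^{4\epsilon}c(S).\tag{4}$$
For $u\in U$, integration by parts and (1) give
$$\int_{\ell(u)}^\infty g_u(y)e^{-y}\,dy=\int_{\ell(u)}^\infty w_u(y)e^{-y}\,dy\ge\frac{p_u}{1+\epsilon}.$$
The function $g_u$ is concave on $[\ell(u),\infty)$ and vanishes at $\ell(u)\le Z-1$. So $g_u(y)\le(1+y-Z)g_u(Z)$ for $y\ge Z$, and therefore
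$$\frac{p_u}{1+\epsilon}\le\int_{z_1}^Zg_u(y)e^{-y}\,dy+2g_u(Z)e^{-Z}.$$
Summing over $U$ and using (4), we get $\sum_{u\in U}p_u\le e^{5\epsilon}(z_2-z_1+3)c(S)$.

At most $\epsilon L+2$ bands are involved. Since $\epsilon L\ge1$, the total is at most
$$\big(e^{5\epsilon}(L+3\epsilon L+6)+20\big)c(S)\le e^{34\epsilon}L\,c(S).\qquad∎$$

A group that is not weak has $c(S)\le e^{3\epsilon}\sum_{u\in G}p_u$. Summing the prices over an optimal cover gives:

> **(★)** If no group is weak and $\sum_{u\in S}p_u\le\lambda c(S)$ for all $S$, then the core's cover costs at most $e^{3\epsilon}\lambda\,\mathrm{OPT}$.

## 3. Proof of Theorem 2

Section 2 uses $n$ only as a bound on the number of live elements in one set, so take $n=\sigma$.

Every inserted or ejected element $u$ enters at once, as a singleton group of a cheapest set containing it, at level $b(u)+1$. After each update, repeat the following steps while either applies.

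* Drop a weak group.
* For a test with gain at least $1+\epsilon$ times its threshold, raise $G(S,B,y)$ to a group of $S$ at level $y$.

By Lemma 4 this terminates, with amortized recourse $O(\epsilon^{-2})$. At termination all tested bands are calm. Lemma 5 and (★) give ratio $e^{37\epsilon}L$.

We store each group's total weight, each test's gain, and worklists of applicable operations. For each $S$ and each level in its tested bands, we also store the list of elements of $S$ at that level. An entry, departure or level change of one element costs $O(f/\epsilon^2)$. Listing $G=G(S,B,y)$ costs $O(|G|+\epsilon^{-2})$. Lemma 4 bounds the total time by $O(TfL/\epsilon^5)$. ∎

## 4. The fast algorithm

The rest of the paper proves Theorem 1. We assume $L\ge\epsilon^{-c_1}$ for a sufficiently large absolute constant $c_1$; this defines $n_0(\epsilon)$.

After every $n$ updates we erase everything written and reinsert the live elements. This affects amortized bounds by a constant factor. So it suffices to analyze one *phase* of $T\le2n$ updates from the empty state. Put
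$$P=L^3,\qquad D=13f(L+2)P.$$

### 4.1 The buffer

Live elements outside the core lie in the *buffer*, on *shelves* $F_i$ for $i\in\mathbb Z$. A pair $(S,i)$ has *capacity* $s=c(S)e^i$ and is either open or closed. Pairs with $s\le1$ are always closed. The others start open.

* **Placing $u$.** Choose a closed pair $(S,i)$ with $u\in S$ and $i$ maximum. Put $u$ on $F_{i+1}$, *owned* by $(S,i)$. Then close each pair $(S',i+1)$ with $u\in S'$ for which $|S'\cap F_{i+1}|$ is now at least the capacity.
* **Reopening.** Whenever a closed pair with $s>1$ has $|S\cap F_i|\le s/2$ and owns at most $s/(4f)$ elements, open it. Remove the elements it owns and place them again.

The buffer's cover consists of the sets $S$ for which some pair $(S,i)$ owns an element. The algorithm outputs the union of the buffer's cover and the core's cover.

**Lemma 6.**

* (a) Always $|S\cap F_i|\le2c(S)e^i$, and every $u\in F_i$ has $i-L-1\le\lfloor b(u)\rfloor<i$.
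* (b) When no reopening is pending, the buffer's cover costs at most $13f\sum_i|F_i|e^{-i}$.
* (c) Any $M$ external insertions and removals take $O(M(f+L))$ time and cause $O(M)$ recourse.

*Proof.* (a) Elements join $S\cap F_i$ only while $(S,i)$ is open. In that case $s>1$ and $|S\cap F_i|<s$ beforehand. The owner $(S,i-1)$ of $u\in F_i$ has capacity at most $n$, so $b(u)\ge b(S)\ge i-1-L$. A cheapest set containing $u$ is always closed at $\lfloor b(u)\rfloor$, so $i>\lfloor b(u)\rfloor$.

(b) A pair owning $o\ge1$ elements has $|S\cap F_i|>s/2$ or $o>s/(4f)$. Hence
$$c(S)\le2|S\cap F_i|\,e^{-i}+4ef\,o\,e^{-(i+1)}.$$
Sum over these pairs and use $2+4e<13$.

(c) Between the closing and the reopening of a pair, at least $s/2$ removals from $S\cap F_i$ occur. Charge the at most $s/(4f)$ released elements to these removals. Each removal is charged at most $1/(2f)$ by each of at most $f$ pairs. So releases make up at most half of all removals, and there are at most $M$ releases. The total number of placements and removals is thus $O(M)$, which bounds the recourse.

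Only the $O(L)$ pairs per set with $1<s\le n$ need counters. Each set keeps the closed ones among them in a sorted doubly linked list; a newly closed pair is always the highest. So a placement or removal costs $O(f)$, including the later reopening of any pairs it closes. A further $O(L)$ time maintains search trees of the nonempty shelves, ordered by $i$ and by $|F_i|e^{-i}$. ∎

### 4.2 The main loop

The *rank* of a core element is $h(u)=\lceil a(u)/\ln2\rceil$. Thus $e^{-a(u)}/2<2^{-h(u)}\le e^{-a(u)}$, and the rank never decreases while $u$ stays in the core. We maintain
$$K=\sum_{u\in\text{core}}2^{-h(u)}.$$

An inserted element is placed in the buffer. A deleted element is removed from wherever it lies. Then we do the following.

1. Run **Stabilize** (Section 5), placing ejected elements in the buffer.
2. If a nonempty shelf has $|F_i|e^{-i}\ge K/D$, *flush* it and return to step 1. Otherwise stop.

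To flush $X=F_i$, remove all of $X$ from the buffer and run rounds $t=i,i-1,\dots,i-L-1$. In round $t$, while some set $S$ contains at least $c(S)e^t$ remaining elements of $X$, these elements enter the core as a group of $S$ at level $t+2$.

By Lemma 6(a), round $\lfloor b(u)\rfloor$ takes place for each $u\in X$. In that round $u$ alone suffices for its cheapest set. So $u$ enters in some round $t\ge\lfloor b(u)\rfloor$, and all the entries are allowed. Keeping the sets in buckets by $\lfloor\ln(\text{remaining count}/c(S))\rfloor$ implements a flush in $O(f|X|+L)$ time.

At the start of round $t$, each $S$ has fewer than $c(S)e^{t+1}$ remaining elements; for $t=i$ this follows from Lemma 6(a). Hence
$$\sum_{u\in S\cap X}e^{-a(u)}\le(L+2)c(S).\tag{5}$$

## 5. Finding the raises

Stabilize applies three rules until none applies.

**Rule 1.** Drop a weak group.

Rule 2 handles the lowest levels of each set by coarse exact counting. Rule 3 handles the other levels by sampling. Applicable rules are kept in worklists, which are updated whenever a stored quantity changes.

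### 5.1 Low levels

Let $H=\lceil\frac18\ln L\rceil$. Each core element has a *posted level* $\tilde\ell(u)$. It is set to $\ell(u)$ on entry and whenever $|\ell(u)-\tilde\ell(u)|\ge H$. For each set $S$ and each level $x\in(b(S),b(S)+3\Lambda]$, we keep the list of elements of $S$ posted at $x$.

**Rule 2.** If this list has at least $\sqrt L\,c(S)e^x$ elements, raise them to a group of $S$ at level $x+2H$.

**Lemma 7.**

* (a) This raise is allowed.
* (b) If Rule 2 does not apply, the elements of $S$ of level below $b(S)+2\Lambda$ have total price at most $\epsilon L\,c(S)$.
* (c) Maintaining the lists takes $O(T(f+L)/\epsilon^3)$ time.

*Proof.* On $J_u=[b(u),b(u)+4\Lambda]$, the second term of $\phi_u$ gives $w_u\ge e^{-4}/\Lambda$. So crossing a subinterval of $J_u$ of length $H$ takes movement at least $e^{-4}H/\Lambda=\Omega(\epsilon)$.

(a) Every listed element crosses $[x+H,x+2H]\subseteq J_u$. The total gain is $\Omega(\epsilon\sqrt L)\,c(S)e^x$. This exceeds $2c(S)e^{x+2H}$, because $e^{2H}=O(L^{1/4})$.

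(b) Each such element lies in one of at most $3\Lambda/\epsilon$ lists. An element posted at $x$ has price at most $20e^{H-x}$. The total is $O(\epsilon^{-2}L^{5/8}\ln L)\,c(S)\le\epsilon L\,c(S)$.

(c) Reposting $u$ from $x_0$ to $x_1$ affects lists only if $\min(x_0,x_1)\le b(u)+3\Lambda$, which we check in constant time. In that case $u$ has crossed a length-$H$ subinterval of $J_u$ since its previous posting. By Lemma 4(a), this happens $O(T/\epsilon^3)$ times, at cost $O(f)$ each. Lemma 4(b) and (d) bound the remaining work. ∎

### 5.2 High levels

A test $(S,B,y)$ is *large* if $B\subseteq[b(S)+\Lambda,\infty)$. Its threshold is then at least $e^\Lambda\ge\Gamma L^{100}$. We maintain an estimate of the gain of every large test.

Represent each core element by a *record* $(u,\ell(u),a(u))$, which determines its contribution to every test. An entry creates a record, and a deletion or ejection kills one. A level change of an element that stays in the core kills its record and then creates a new one. Number these *events* $1,2,\dots$. By Lemma 4 there are $O(TL/\epsilon^3)\le n^2$ of them.

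For an interval $I$ of events, let $I^+$ be the records created in $I$ and alive at its end. Let $I^-$ be the records alive at its start and killed in it. The change of a gain over $I$ equals the contribution of $I^+$ minus that of $I^-$.

After event $t$, the binary expansion of $t$ partitions $(0,t]$ into at most $3L$ dyadic intervals. Passing from $t-1$ to $t$ discards some intervals and adds one interval $I$ that ends at $t$. At that moment we compute $I^+$ and $I^-$ by scanning $I$. We then sample each of their records with probability $q=L^{-3}$, using fresh coins.

The *estimate* of a test is $1/q$ times the signed contribution of the sampled records of the current intervals. Estimates are stored explicitly. We add an interval's sample when the interval appears and subtract it when the interval is discarded.

The total length of all intervals is $O(TL^2/\epsilon^3)$, and a sampled record costs $O(f/\epsilon^2)$. So the expected time is
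$$O\big(TL^2\epsilon^{-3}(1+qf\epsilon^{-2})\big)=O\big(T(f+L^3)\big).\tag{6}$$

**Rule 3.** If a large test has estimate at least $1+2\epsilon$ times its threshold, obtain $G(S,B,y)$ from the index of Section 6. If raising it to a group of $S$ at level $y$ is allowed, do so. Otherwise *abort*: rebuild with the algorithm of Theorem 2 and use that algorithm for the rest of the phase.

Only allowed operations are ever performed, so Lemma 4 holds for every outcome of the coins.

Call the state after an event *sparse* if its records satisfy
$$\sum_{u\in S}e^{-a(u)}\le P\,c(S)\quad\text{for all }S.$$
Call the phase *good* if all its states are sparse, it does not abort, and whenever Stabilize ends,
$$\sum_{u\in S}p_u\le e^{35\epsilon}L\,c(S)\quad\text{for all }S.\tag{7}$$

**Lemma 8.** The phase is good with probability at least $1-e^{-L^3}$.

*Proof.* Call a sampled interval *bad* if the states at its two ends are sparse and, for some large test with threshold $s$, its sample misestimates the change in gain by more than $\epsilon s/(3L)$.

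Condition on the whole history before an interval $I$ is sampled, including the adversary's choices. This fixes $I^+$, $I^-$ and both end states. Suppose those states are sparse, and fix a large test $(S,B,y)$ with threshold $s$.

A contributing record has $e^{a(u)}\le\Gamma e^y$ by Lemma 3, and it is alive at one end of $I$. So at most $2P\Gamma s$ records contribute. Their terms in the estimate are independent, and each ranges over an interval of length at most $A/q$. By Hoeffding's inequality, the probability of too large an error is at most
$$2\exp\left(-\frac{2(\epsilon s/(3L))^2}{2P\Gamma s\,(A/q)^2}\right)\le e^{-L^{80}}.$$
Here we used $s\ge\Gamma L^{100}$ and $1/\epsilon\le A\le L$.

There are at most $n^2$ intervals, each affects $O(nf/\epsilon^2)$ tests, and $f\le e^{L^2}$. So with probability at least $1-e^{-L^3}$, no interval is bad. Assume this, and argue by induction on time.

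Suppose all states so far are sparse. Then every estimate is within $\epsilon s$ of the true gain, so Rule 3 does not abort. When Stabilize ends, every band with large tests for $S$ is calm for $S$. These bands cover $[b(S)+2\Lambda,b(S)+L)$, so Lemmas 5 and 7(b) give (7).

By (2), $p_u\ge e^{-2}L^{-1}e^{-a(u)}$. So (7) implies $\sum_{u\in S}e^{-a(u)}\le2e^2L^2c(S)$. Until Stabilize next ends, anchors only increase and at most one flush occurs. By (5), the sum stays at most $(2e^2L^2+L+2)c(S)\le P\,c(S)$. All states in that period are therefore sparse, which completes the induction. ∎

## 6. The index

Rule 3 must list the elements of $S$ below a given level, although $S$ has not been told of most level changes. Let $R=2^\rho$ be the least power of two that is at least $\sqrt f\,L^3$.

The index partitions the core into *blocks*, independently of the groups. Each block has a *type* $(i,k)$. To *register* a nonempty set $Y$ of elements of equal rank $h$ is to make it a new block of type $(h,\lceil\log_2|Y|\rceil)$.

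After a flush, we split the flushed elements by rank, into at most $L+2$ parts, and register each part. Then, while two blocks have the same type $(i,k)$:

1. Merge them into one block of type $(i+1,k+1)$.
2. Take out its elements of rank exactly $i-\rho$, if there are any, and register them.

An element that leaves the core leaves its block. Blocks keep their types, even when empty.

Ranks never decrease, so by induction a block $X$ of type $(i,k)$ satisfies
$$|X|\le2^k,\qquad h(u)\ge i-\rho\quad\text{for all }u\in X.\tag{8}$$
In a good phase it also satisfies
$$|S\cap X|\le P\,c(S)\,2^i\quad\text{for all }S.\tag{9}$$
Indeed, sparsity gives (9) at registration, and a merge adds two such bounds.

Registration will cost $O(f)$ per element, while merging costs only $O(1)$ per element. The next lemma shows that registration is rare. It is the reason for the flush condition in Section 4.2.

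**Lemma 9.** For every outcome of the coins, the total size $V$ of all registered sets is $O(T/\epsilon)$. All types have $0\le k\le3L$, and merging takes $O(VL)$ time apart from registrations.

*Proof.* In this proof logarithms are base 2, and $\log^+=\max(0,\log)$. Regard the parts of a flush as entering in order of decreasing rank. Let $K_u$ be the value of $K$ just after the part containing $u$ entered. A re-entering element gets a new value $K_u$.

*Claim.* If all elements of $Y$ currently have rank $h$, then the $t$-th smallest value of $K_u$ over $Y$ is at least $t2^{-h}$.

To see this, take the $t$ elements with the smallest values. When the last of them entered, all $t$ were in the core with ranks at most $h$. So that element's value is at least $t2^{-h}$, which proves the claim.

For an element $u$ in a block of type $(i,k)$, let $\kappa_u=2^{k-i}$. Step 1 of a merge preserves $\kappa_u$. Use the potential
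$$\Psi=\sum_{u\in\text{core}}\log^+(K_u/\kappa_u)\ge0.$$
Departures from the core do not increase it.

*Flushes.* Let $X=F_j$ be flushed, and let $Y$ be its part of rank $h$. Entry levels are at most $j+2$, so $e^{-j}\le15\cdot2^{-h}$. Before the flush, $K\le D|X|e^{-j}$. The parts up to and including $Y$ add at most $|X|2^{-h}$. So for $u\in Y$ we have $K_u\le16D|X|2^{-h}$ and $\kappa_u\ge|Y|2^{-h}$. By concavity of the logarithm, $\Psi$ increases by at most
$$\sum_Y|Y|\log\frac{16D|X|}{|Y|}\le|X|\log\big(16D(L+2)\big)=O(\rho|X|).$$

*Merges.* Suppose a merge of two blocks of type $(i,k)$ registers a set $Y$ of size $\nu$ and rank $h=i-\rho$. Put $N=2^k$. For $u\in Y$, the value $\kappa_u$ changes from $\kappa=N2^{-i}$ to some $\kappa'\in[\nu2^{-h},2\nu2^{-h}]$. In particular, $\kappa'/\kappa\ge R\nu/N$. By the claim,
$$\sum_{u\in Y}\log^+\frac{\kappa'}{K_u}\le\sum_{t=1}^{\nu}\log\frac{2\nu}t\le\nu\log(2e).$$
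Also, for each $u\in Y$,
$$\log^+\frac{K_u}{\kappa}-\log^+\frac{K_u}{\kappa'}\ \ge\ \log\frac{\kappa'}{\kappa}-\log^+\frac{\kappa'}{K_u}.$$
So $\Psi$ decreases by at least
$$\nu\log\frac{R\nu}{2eN}\ \ge\ \frac\rho2\,\nu-\frac{3N}{\sqrt R}.$$
The last step uses $\nu\ln(\nu/z)\ge-z/e$ with $z=2eN/\sqrt R$.

*Summing up.* Consider any moment, and let $V$ be the volume registered so far. The sum of $2^k$ over all blocks is at most $2V$, so every $k\le\log(2V)$. Each merge increases the sum of $k2^k$ over all blocks by at least $2N$. Hence
$$\sum_{\text{merges}}N\le V\log(2V).\tag{10}$$
Let $V_0$ be the volume registered directly by flushes. By Lemma 4(b), $V_0=O(T/\epsilon)$. Since $\Psi\ge0$,
$$\frac\rho2(V-V_0)\le O(\rho V_0)+\frac{3V\log(2V)}{\sqrt R}.$$
While $V\le2n^2$, the last term is at most $\rho V/4$, because $\sqrt R\ge L^{3/2}$. Then $V=O(V_0)<n^2$. One registration adds at most $n$ to $V$, so $V$ never exceeds $2n^2$. Thus $V=O(T/\epsilon)$ throughout, and $k\le\log(2n^2)\le3L$.

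Keeping the blocks in a search tree by type, a merge costs $O(N+L)$. Now (10) gives the time bound. ∎

**Lemma 10.** In a good phase, all registrations and all queries of Rule 3 take total time $O(Tf/\epsilon)+T\,L^{O(1/\epsilon)}$.

*Proof.* Each registration of $u$ creates a *ticket* that points to $u$ and to its block. Merges update the block pointer. The ticket becomes *void* when $u$ is taken out of its block or leaves the core.

Each set $S$ keeps a collection of *bundles*, which are linked lists of pointers to tickets. All non-void tickets in one bundle belong to the same block, and merges preserve this property. Registering $u$ adds a one-pointer bundle to each set containing $u$. Merging itself does not touch any bundle.

Consider a query for a large test $(S,B,y)$ with threshold $s\ge1$. By Lemma 3 and (8), an element of level below $y$ lies in a block with
$$2^i\le R\,2^{h(u)}\le2R\Gamma e^y.$$
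Call a block *relevant* if $2^i\le2R\Gamma e^y$. Every test for $S$ has $y\le b(S)+2L$. So if $c(S)2^i>2R\Gamma e^{2L}$, neither the block nor any block it merges into is ever relevant for $S$. Call such a block *useless* for $S$.

The query makes two passes over the bundles of $S$.

1. Delete void tickets from the front of each bundle, and so learn its block. Discard the bundle if it is empty or its block is useless. Concatenate bundles of the same block, using a scratch pointer in the block.
2. Traverse the bundles of relevant blocks. Delete void tickets, and report the elements that belong to $G(S,B,y)$.

This reports exactly $G(S,B,y)$. Over the whole phase, the deletions, discards and concatenations cost $O(fV)$, since only $O(fV)$ pointers are created.

It remains to count the bundles that survive the first pass and the non-void tickets read in the second. At query time there is at most one block per type, so there are $O(L)$ blocks for each $i$. By (9), the block of a surviving bundle has $1/P\le c(S)2^i\le2R\Gamma e^{2L}$. So at most $O(LPR\Gamma)$ bundles survive. Again by (9), the number of non-void tickets read is
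$$\sum_{i:\ 2^i\le2R\Gamma e^y}O(L)\,P\,c(S)\,2^i=O(LPR\Gamma s).$$

In a good phase, each query is followed by a raise with $c(S)e^y=s$. By Lemma 4(c), these costs total
$$O(T\epsilon^{-2}LPR\Gamma)=T\sqrt f\,L^{O(1/\epsilon)}\le T\big(f+L^{O(1/\epsilon)}\big).$$
Finally, $fV=O(Tf/\epsilon)$ by Lemma 9. ∎

## 7. Proof of Theorem 1

**Feasibility and recourse.** Every live element is covered by its group or by its owner. Every flush makes at least one element enter, so the main loop terminates by Lemma 4.

The core has recourse $O(T/\epsilon^2)$ by Lemma 4(c). The buffer receives $O(T/\epsilon)$ external operations by Lemma 4(b), so its recourse is $O(T/\epsilon)$ by Lemma 6(c). An abort adds $O(T/\epsilon^2)$ by Theorem 2. None of these bounds depends on the coins.

**Approximation.** By Lemma 8, the phase is good with probability at least $1-n^{-\ln n}$. Consider the end of an update in a good phase. By (7) and (★), the core's cover costs at most $e^{38\epsilon}L\,\mathrm{OPT}$. Summing the sparsity condition over an optimal cover gives $K\le P\,\mathrm{OPT}$.

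Every nonempty shelf has $e^{-i}\le|F_i|e^{-i}<K/D$. At most $L+1$ of these shelves have $e^{-i}\ge K/(Dn)$, and the others together contribute at most $K/D$ to $\sum_i|F_i|e^{-i}$. By Lemma 6(b), the buffer's cover costs at most
$$13f(L+2)K/D=K/P\le\mathrm{OPT}.$$
Including the rounding of costs, the ratio is at most $e^\epsilon(e^{38\epsilon}L+1)=(1+O(\epsilon))\ln n$.

**Time.** The costs in a phase are as follows.

| Work | Time | Source |
|---|---|---|
| Core operations | $O(TL/\epsilon^3)$ | Lemma 4 |
| Buffer and flushes | $O(T(f+L)/\epsilon)$ | Lemmas 4 and 6 |
| Posted lists | $O(T(f+L)/\epsilon^3)$ | Lemma 7 |
| Sampling, in expectation | $O(T(f+L^3))$ | (6) |
| Merges | $O(TL/\epsilon)$ | Lemma 9 |
| Registrations and queries, in a good phase | $O(Tf/\epsilon)+TL^{O(1/\epsilon)}$ | Lemma 10 |

In a phase that is not good, registrations still cost $O(fV)$, and there are $O(T/\epsilon^2)$ queries costing $O(V)$ each. An abort costs $O(TfL/\epsilon^5)$. These costs total $Tf\,n^{O(1)}$ and arise with probability at most $e^{-L^3}$, so they add $O(Tf)$ in expectation.

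The expected amortized update time is therefore $O(\epsilon^{-3}f)+(\log n)^{O(1/\epsilon)}$. ∎
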